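# Random Matrix Statistics on Graphs: from Quantum Ergodicity to Universality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We add an i.i.d. diagonal potential to an arbitrary real symmetric matrix. Suppose that in one energy window containing many levels, the local density of states is non-degenerate and the quantum variance tends to zero, at any rate. We prove that the eigenvalues at the centre of the window then have GOE statistics and that the individual eigenfunctions are Gaussian. The hypothesis is also necessary. By the same method we treat the Anderson model on any sequence of expanders of bounded degree, with no condition on cycles. The two conclusions hold throughout the absolutely continuous spectrum of the Benjamini–Schramm limit, and almost all the remaining eigenfunctions live on a vanishing proportion of the vertices.

## 1. Introduction

### 1.1. The problem

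Localized eigenfunctions are expected to come with Poisson statistics, and delocalized ones with random matrix statistics. Minami [Mi] proved the first implication. In physics the second takes the form of the Thouless criterion [AlS]: if a wave spreads over the whole sample long before individual levels can be resolved, then the levels obey Wigner–Dyson statistics.

Anantharaman and Sabri [AS] showed that on expanders converging to a tree, a strong form of absolutely continuous spectrum implies quantum ergodicity. Their theorem tests most eigenfunctions against one observable. As they point out, it allows each eigenfunction to occupy a small set of its own. It also says nothing about level statistics.

We prove a version of the Thouless criterion that is valid on every graph. We then answer both questions on every family of expanders of bounded degree.

### 1.2. The results

Let $X_N$ be a deterministic real symmetric matrix indexed by a set $V_N$ of $N$ vertices. Nothing else is assumed about it. We study $H_N=X_N+W$, where $W$ is diagonal.

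**(POT)** The $W_x$, $x\in V_N$, are i.i.d. with a fixed bounded density $\rho$.

Fix $E\in\mathbb R$, and put $L=H_N-E$ and $R^\varepsilon=(L-i\varepsilon)^{-1}$. Let $(\lambda_j,\psi_j)$ be a real orthonormal eigensystem, numbered by increasing $|\lambda_j-E|$. We write $\langle f\rangle=N^{-1}\sum_xf(x)$ and identify functions with diagonal matrices. The letter $y$ always denotes a uniform vertex independent of $W$.

The quantum variance in a window of width $\eta$, with off-diagonal elements included, is
$$\mathrm{Var}_\eta(f)=\frac\eta N\operatorname{tr}(f\operatorname{Im}R^\eta f\operatorname{Im}R^\eta)=\frac1{N\eta}\sum_{i,j}\frac{|(\psi_i,f\psi_j)|^2}{\big(1+\frac{(\lambda_i-E)^2}{\eta^2}\big)\big(1+\frac{(\lambda_j-E)^2}{\eta^2}\big)}.$$
Our assumptions concern one deterministic sequence $\eta=\eta_N$ with $\eta\to0$ and $N\eta\to\infty$.

**(DOS)** The variables $1/\operatorname{Im}R^\eta(y,y)$ are tight.

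**(MIX)** $\displaystyle\sup_{f:V_N\to[-1,1]}\ \inf_{|t|\le1}\mathrm{Var}_\eta(f-t)\to0$ in probability.

Put
$$g_x=R^\eta(x,x),\qquad \kappa_N=\frac{\langle\operatorname{Im}g\rangle}\pi,\qquad s_x=\frac{\operatorname{Im}g_x}{\langle\operatorname{Im}g\rangle},\qquad \xi_j(x)=\sqrt{N/s_x}\,\psi_j(x).$$
Let $M_\alpha(\psi)=\max_{|\Lambda|\le\alpha N}\sum_{x\in\Lambda}\psi(x)^2$. Note that the maximizing set depends on $\psi$. We write $\gamma_k$ for the standard Gaussian measure on $\mathbb R^k$, and $\mathrm{Sine}_1$ for the bulk limit of the GOE, with intensity one.

**Theorem 1.1.** *Assume* (POT), (DOS) *and* (MIX).

1. *If $\varepsilon_N\le\eta$ and $N\varepsilon_N\to\infty$, then $R^{\varepsilon_N}(y,y)-g_y\to0$ in probability.*
2. *For every $k$ and every bounded continuous $F$,*
$$\langle F(s,\xi_1,\dots,\xi_k)\rangle-\int\langle F(s,t)\rangle\,\gamma_k(dt)\to0\quad\text{in probability}.$$
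*Moreover $\lim_{\alpha\downarrow0}\limsup_N\mathbb E\,M_\alpha(\psi_k)=0$.*
3. *The point process $\sum_j\delta_{N\kappa_N(\lambda_j-E)}$ converges in law to $\mathrm{Sine}_1$.*

The assumptions cannot be weakened.

**Proposition 1.2.** *Assume* (POT). *Suppose that (2) and (3) hold for some positive random $\kappa_N$ and $s_x$ such that $\langle s\rangle=1$, $s_y$ is uniformly integrable, and $1/s_y$ and $\log\kappa_N$ are tight. Then* (DOS) *and* (MIX) *hold for some $\eta$.*

Theorem 1.1 applies to boxes of $\mathbb Z^d$ at any disorder, and reduces GOE statistics there to an estimate at a single mesoscopic scale. We do not verify that estimate on $\mathbb Z^d$.

### 1.3. Case of expanders

Now let $X_N$ be the adjacency matrix of a deterministic graph $G_N$ with degrees at most $D$.

**(EXP)** There is $c_0>0$ such that every set of $m\le N/2$ vertices has at least $c_0m$ boundary edges.

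**(BSC)** $G_N$ converges in the Benjamini–Schramm sense to a random rooted graph $(G,o)$.

The second condition always holds along a subsequence, and $G$ need not be a tree. Let $\mathcal H$ be the adjacency operator of $G$ plus an i.i.d. potential of density $\rho$. For almost every $E$, the limits $\mathcal G(x,x')=\lim_{\varepsilon\downarrow0}(\mathcal H-E-i\varepsilon)^{-1}(x,x')$ almost surely exist and are finite. Let $I_{ac}$ be the set of such $E$ for which
$$\kappa(E):=\pi^{-1}\,\mathbb E\operatorname{Im}\mathcal G(o,o)>0 .$$
This set is an essential support of the absolutely continuous spectrum.

**Theorem 1.3.** *Assume* (POT), (EXP) *and* (BSC), *and let $E\in I_{ac}$. If $\eta\to0$ slowly enough, then the three conclusions of Theorem 1.1 hold. Moreover, in probability, $\kappa_N\to\kappa(E)$ and the empirical law of $s$ converges to the law of $\operatorname{Im}\mathcal G(o,o)/\pi\kappa(E)$.*

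Let $\mathcal N(J)=\mathbb E(\delta_o,1_J(\mathcal H)\delta_o)$. The next statement says that on expanders, spectral and spatial delocalization coincide.

**Corollary 1.4.** *Assume* (POT), (EXP) *and* (BSC). *For every bounded interval $I$ and every continuous $F$ on $[0,1]$,*
$$\lim_{\alpha\downarrow0}\limsup_N\Big|\frac1N\mathbb E\sum_{\lambda_j\in I}F(M_\alpha(\psi_j))-F(0)\,\mathcal N(I\cap I_{ac})-F(1)\,\mathcal N(I\setminus I_{ac})\Big|=0 .$$

For suitable disorder, absolutely continuous spectrum is known to exist on regular trees [Kl, AW1, AL]. It is also known on some graphs with many short cycles, such as Bethe strips [KS] and hyperbolic square lattices [BO].

### 1.4. Relation with previous work

The quantum ergodicity theorems of [ALM, AS] require a tree limit, and [AS] also requires inverse moments of the Green function. Bordenave, Letrouit and Sabri [BLS] treat Schreier graphs beyond trees. Liu and Lopatto [LL] prove an averaged form of delocalization for the Anderson model on random regular graphs. These results do not reach the scale of the level spacing.

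On random regular graphs, Backhausz and Szegedy [BaS] proved that all almost eigenvectors are Gaussian, possibly with variance zero; see also [DM]. Bulk universality at fixed degree was proved in [O1] and by He, Huang and Wang [HHW], who also show that the variance is one. The closest result to ours is [O2], which gives GOE statistics on random regular graphs with a weak uniform potential. In these works the graph is random and locally a tree. Here it is fixed, and only the diagonal is random. For band matrices, quantitative quantum unique ergodicity is a known route to universality [BEYY], through the randomness of the off-diagonal entries and Dyson Brownian motion.

We borrow several ideas.

- The aim of proving that *all* quasimodes are Gaussian comes from [BaS].
- The combination of Gaussian eigenvector marks with invariance under a local move appears in [HHW], where the limit is identified by the loop equations of [BH]. We use a scattering matrix instead, whose link with circular ensembles is familiar in physics [Br].
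- Microscopic limits of Herglotz functions are studied in [AW2].
- The selection rule of Section 3 is the exponential mechanism of [MT]. The random thresholds of Section 6 also come from differential privacy [DR].

### 1.5. Outline of the proof

Theorems 1.1 and 1.3 are proved together. The one operation we use is to resample the potential at a single vertex.

**Step 1.** If non-Gaussian quasimodes exist, one of them can be chosen in a way that reveals little about any single $W_y$.

**Step 2.** Products of two resolvents with an observable built from this quasimode only see the mean of the observable. This is where (MIX) or (EXP) enters.

**Step 3.** A certain operator $Q$ has small norm. Comparing its action before and after resampling gives Stein's equation, so all quasimodes are Gaussian.

**Step 4.** A Gaussian vector with covariance $\operatorname{Im}R^\varepsilon$ is a quasimode. This carries the Green function unchanged down to the scale $1/N$, and so no mass of an eigenfunction can escape.

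**Step 5.** The eigenvalues are the points where the eigenphases of a scattering matrix cross zero. These phases start from the circular orthogonal ensemble and move at an almost constant speed.

## 2. Basic identities

### 2.1. Resolvents and resampling

We write $\|u\|_N=\langle|u|^2\rangle^{1/2}$. The symbol $\|\cdot\|$ denotes the Euclidean or operator norm, and $\|\cdot\|_1$ the trace norm. Limits of random variables are in probability unless stated otherwise.

The Ward identity reads $\varepsilon R^\varepsilon\overline{R^\varepsilon}=\operatorname{Im}R^\varepsilon$. By Schur's formula,
$$R^\varepsilon(y,y)=(W_y-S^\varepsilon)^{-1},\tag{2.1}$$
where $S^\varepsilon$ is the value at $E+i\varepsilon$ of a Herglotz function that does not depend on $W_y$. For any Herglotz function $F$, the quantity $\varepsilon\operatorname{Im}F(E+i\varepsilon)$ increases with $\varepsilon$, while $\varepsilon^{-1}\operatorname{Im}F(E+i\varepsilon)$ decreases. Integrating (2.1) over $W_y$ gives, for $Y=\operatorname{Im}R^\varepsilon(y,y)$,
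$$\mathbb EY\le\pi\|\rho\|_\infty,\qquad \mathbb E[Y;Y>M]\le\pi\|\rho\|_\infty\,\mathbb P(\operatorname{Im}S^\varepsilon<1/M).\tag{2.2}$$
By (2.1), $|R^\varepsilon(y,y)|$ is always tight. Under (DOS), therefore, $g_y$ and $S^\eta$ are tight in the open half-plane $\mathbb C^+$, and $\operatorname{Im}g_y$ is uniformly integrable.

We use the generalized Minami estimate of [BHS], which allows an arbitrary self-adjoint background. For every interval $J$ and every $m\ge1$,
$$\mathbb P(\#\{j:\lambda_j\in J\}\ge m)\le(\pi\|\rho\|_\infty N|J|)^m/m!\,.\tag{2.3}$$
Suppose that $N\varepsilon_N\to\infty$. Apply (2.3) to the intervals $J=[E-2^l\varepsilon_N,E+2^l\varepsilon_N]$, $l\ge0$, with $m$ a large multiple of $N|J|$, and sum over $l$. With probability tending to one,
$$N^{-1}\operatorname{tr}\operatorname{Im}R^\varepsilon\le C\quad\text{for all }\varepsilon\ge\varepsilon_N.\tag{2.4}$$

Let $W'$ be obtained from $W$ by replacing $W_y$ with an independent copy $W'_y$. A prime denotes a quantity computed from $W'$. Put
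$$R=R^\eta,\qquad r=R\delta_y,\qquad\Delta=W_y'-W_y,\qquad\omega=(1+\Delta g_y)^{-1}.$$
Then
$$R'=R-\Delta\omega\,rr^T,\qquad R'\delta_y=\omega r,\qquad\operatorname{Im}\omega=-\Delta|\omega|^2\operatorname{Im}g_y.\tag{2.5}$$
The same formulas hold at every scale, and $\|R'^\varepsilon-R^\varepsilon\|_1\le2/\varepsilon$ because the difference has rank one. Under (DOS), $\log|\Delta|$ and $\log|\omega|$ are tight. Finally, $\omega/\bar\omega$ is an injective function of $W_y'$.

### 2.2. Plateaus

We call $\eta$ a *plateau* if (DOS) holds and $R^\varepsilon(y,y)-g_y\to0$ for every deterministic sequence $\varepsilon$ with $\log(\varepsilon/\eta)$ bounded.

**Lemma 2.1.** *Assume* (DOS) *and $N\varepsilon_N\to\infty$. Let an event $\mathcal A$, a scale $\varepsilon\ge\varepsilon_N$ and a tight variable $\sigma\ge0$ be functions of $W$ and of independent auxiliary variables. Suppose that resampling changes $(1_{\mathcal A},\varepsilon)$ with probability $o(1)$, and that*
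$$\operatorname{Im}R^\varepsilon(y,y)/\operatorname{Im}g_y-\sigma\to0\quad\text{on }\mathcal A.$$
*Then $R^\varepsilon(y,y)-g_y\to0$ on $\mathcal A\cap\{\sigma\ge c\}$, for every $c>0$.*

*Proof.* By the trace norm bound, resampling changes the ratio at an independent uniform vertex by $o(1)$. Hence $\sigma'-\sigma\to0$ on $\mathcal A$. Since $(W',y)$ has the law of $(W,y)$, the hypothesis gives
$$\operatorname{Im}(W_y'-S^\varepsilon)^{-1}-\sigma\operatorname{Im}(W_y'-S^\eta)^{-1}\to0\quad\text{on }\mathcal A.$$
Here $W_y'$ is independent of $(1_{\mathcal A},\sigma,S^\varepsilon,S^\eta)$. Take a subsequential limit in law $(\sigma,S,S_0)$ on $\mathcal A$, allowing $S$ to be real or infinite. We have $S_0\in\mathbb C^+$, and $\operatorname{Im}(t-S)^{-1}=\sigma\operatorname{Im}(t-S_0)^{-1}$ for $\rho$-almost every $t$. If $\sigma>0$, both sides are the same nonzero rational function of $t$. Comparing poles gives $S=S_0$, and (2.1) concludes. ∎

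Write $\langle f\rangle_\eta=\langle sf\rangle$.

**Lemma 2.2.** *Under* (DOS) *and* (MIX), *$\eta$ is a plateau. Moreover, let each of $R_1,R_2$ be of the form $R^\varepsilon$ or $\overline{R^\varepsilon}$ with $\log(\varepsilon/\eta)$ bounded. Then*
$$\sup_{|f|\le1}\frac\eta N\,\|R_1(f-\langle f\rangle_\eta)R_2\|_1\to0.\tag{2.6}$$

*Proof.* Let $f_0=f-t$, with $t$ given by (MIX). Put $B=\operatorname{Im}R$ and $\Pi=1(|L|\le m\eta)$. Then
$$\operatorname{rank}\Pi\le2m\eta\operatorname{tr}\operatorname{Im}R^{m\eta},\qquad\operatorname{tr}(1-\Pi)B\le\tfrac2m\operatorname{tr}\operatorname{Im}R^{m\eta}.$$
Splitting with $\Pi$ and using Cauchy–Schwarz,
$$\|B^{1/2}f_0B^{1/2}\|_1\le\big(\operatorname{rank}\Pi\cdot N\,\mathrm{Var}_\eta(f_0)/\eta\big)^{1/2}+2\big(\operatorname{tr}(1-\Pi)B\cdot\operatorname{tr}B\big)^{1/2}.$$
Let $N\to\infty$ and then $m\to\infty$. By (2.2), the left side is $o(N)$ uniformly in $f$. Taking the trace shows that we may replace $t$ by $\langle f\rangle_\eta$. Each $R_i$ equals $(B/\eta)^{1/2}$ times a bounded function of $L$, so (2.6) follows.

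Now put $\sigma=\operatorname{tr}\operatorname{Im}R^\varepsilon/\operatorname{tr}B$, which is bounded above and below. Let $f(x)$ be the sign of $\operatorname{Im}R^\varepsilon(x,x)-\sigma\operatorname{Im}g_x$. The average absolute value of this difference equals $N^{-1}\operatorname{tr}((f-\langle f\rangle_\eta)\operatorname{Im}R^\varepsilon)$, which tends to zero by (2.6) and the Ward identity. Lemma 2.1 applies. ∎

**Lemma 2.3.** *If $\eta$ is a plateau, then $\eta\sum_x|R(x,y)|^2\min(|R(x,y)|,1)^2\to0$.*

*Proof.* Let $x$ be a second uniform vertex. In this proof we resample at $x$. Let $\mathfrak m$ be the measure with density $N\eta|R(x,y)|^2$. We must show that $R(x,y)\to0$ in $\mathfrak m$-measure.

By the Ward identity, the marginals of $\mathfrak m$ on $(W,W_x',x)$ and on $(W,y)$ have the uniformly integrable densities $\operatorname{Im}g_x$ and $\operatorname{Im}g_y$. Events of small probability in either set of variables thus have small $\mathfrak m$-measure. In particular $\log|\Delta|$ and $\log|\omega|$ are tight under $\mathfrak m$. Since $R'(x,y)=\omega R(x,y)$, events of small probability in $(W',y)$ also have small $\mathfrak m$-measure.

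Fix $t>1$, and use the plateau property at $y$ for both $W$ and $W'$. By (2.5),
$$\Delta\omega\,R(x,y)^2-\Delta\tilde\omega\,R^{t\eta}(x,y)^2\to0$$
in $\mathfrak m$-measure, where $\tilde\omega=(1+\Delta R^{t\eta}(x,x))^{-1}$ satisfies $\tilde\omega/\omega\to1$. Hence $R(x,y)\to0$ on the set where $|R^{t\eta}(x,y)|\le|R(x,y)|/2$. The complement has measure at most $4t^{-1}\mathbb E\operatorname{Im}R^{t\eta}(y,y)\le C/t$. Let $t\to\infty$. ∎

### 2.3. Green functions on the limit graph

Consider the setting of Theorem 1.3. For fixed $\varepsilon$, the entries of $R^\varepsilon$ near a vertex are uniformly approximated by functions of a large ball, by the Combes–Thomas bound. So $(G_N,y,W,R^\varepsilon)$ converges locally in law, and vertex averages of bounded continuous local functions obey the law of large numbers. Both facts hold locally uniformly in $\varepsilon>0$.

Let $\eta\to0$ so slowly that $N\eta\to\infty$ and both facts hold for the pair $(R^\eta,R^\varepsilon)$, with limit $(\mathcal G,\mathcal G)$, whenever $\log(\varepsilon/\eta)$ is bounded. With $\mathcal L=\mathcal H-E$, we have $\mathcal L\mathcal G=\mathcal G\mathcal L=1$ entrywise, and $\operatorname{Im}\mathcal G$ is positive semidefinite.

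**Lemma 2.4.** *Almost surely, $\operatorname{Im}\mathcal G(x,x)>0$ for all $x$, and $(\operatorname{Im}\mathcal G)1_\Lambda\ne0$ for every finite nonempty $\Lambda$.*

*Proof.* Let $O=\{z:\operatorname{Im}\mathcal G(z,z)>0\}$. For $z\in O$ we have $(\mathcal G1_\Lambda)(z)=\beta/(W_z-S)$, where $\beta$ and $S\in\mathbb C^+$ do not depend on $W_z$. Almost surely, therefore,
$$(\mathcal G1_\Lambda)(z)\text{ is zero or non-real, for all finite }\Lambda\text{ and all }z\in O.\tag{2.7}$$
If $x\notin O$, then $\operatorname{Im}\mathcal G(x,\cdot)=0$ by positivity, so $\mathcal G(x,z)=0$ for $z\in O$. Thus $[\mathcal L,1_O]=\mathcal L[1_O,\mathcal G]\mathcal L=0$, and $O$ is either empty or the whole graph.

It follows that the set $\{x:\operatorname{Im}g_x>\delta\}$ has a vanishing density of boundary edges, as $N\to\infty$ and then $\delta\to0$. Its own density tends to $\mathbb P(o\in O)$, which is positive. By (EXP), this probability is one.

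Finally, if $(\operatorname{Im}\mathcal G)1_\Lambda=0$, then (2.7) gives $\mathcal G1_\Lambda=0$. Applying $\mathcal L$ gives $1_\Lambda=0$. ∎

So $\eta$ is a plateau. The last sentence of Theorem 1.3 follows from the law of large numbers and the uniform integrability of $\operatorname{Im}g_y$. **In Sections 3–7 we assume the hypotheses of either theorem.**

## 3. Step 1: A stable choice of quasimode

Give each vertex the mark $m_x=(W_x,g_x)$. For $u:V_N\to\mathbb R^k$, let $\nu(u)$ be the empirical law of $(m_x,u_x)$ on $\Omega=\mathbb R\times\mathbb C^+\times\mathbb R^k$. Let $\mathfrak G$ be the set of laws on $\Omega$ under which $u/\sqrt{\operatorname{Im}g}$ is a centred Gaussian vector, possibly degenerate, independent of $m$. This set is weakly closed. We metrize weak convergence by
$$d(\nu,\tilde\nu)=\sum_{i\ge1}2^{-i}\Big|\int\varphi_i\,d(\nu-\tilde\nu)\Big|,$$
where the $\varphi_i\in C_c^\infty(\Omega)$ have $C^2$ norm at most one.

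**Proposition 3.1.** *For any $k$, any $C$ and any $\delta_N\to0$,*
$$\sup\{d(\nu(u),\mathfrak G):\ \|u\|_N\le C,\ \|LRu\|_N\le\delta_N\}\to0.$$

The proof occupies Sections 3–5. It starts from the following lemma.

**Lemma 3.2.** *Let $\mu$ be a probability measure and $\Psi$ a bounded function, both depending on $N$. Given $W$, draw $w$ from $\pi_W(dw)=Z(W)^{-1}e^{\Psi(W,w)}\mu(dw)$, independently of $(y,W'_y)$. Suppose that $\Psi(W,w)-\Psi(W',w)$ is tight. Then for every $\epsilon>0$ there is $C_\epsilon$ such that, for all $N$ and all measurable sets $\mathcal A$,*
$$\mathbb P((W',w,y)\in\mathcal A)\le C_\epsilon\,\mathbb P((W,w,y)\in\mathcal A)+\epsilon.$$

*Proof.* The ratio $Z(W')/Z(W)=\int e^{\Psi(W',\cdot)-\Psi(W,\cdot)}d\pi_W$ is bounded below in probability. The pair $(W,W')$ is exchangeable, so the ratio is also bounded above in probability. Hence $\frac{d\pi_W}{d\pi_{W'}}(w)\le C_\epsilon$ outside an event of probability $\epsilon$. If $w$ were drawn from $\pi_{W'}$, the triple $(W',w,y)$ would have the law of $(W,w,y)$. ∎

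Suppose that Proposition 3.1 fails. Then, along a subsequence, there is an event $\mathcal B$ of probability bounded below on which $\langle\operatorname{Im}g\rangle\le C_1$ and some admissible $u_0$ has $d(\nu(u_0),\mathfrak G)\ge4\delta$. Choose $\tau>0$ with $2k\tau^2C_1\le\delta^2$. Let $\mu$ be the law of $w:V_N\to\mathbb R^k$ with i.i.d. $N(0,\tau^2/\eta)$ coordinates. Define
$$\zeta=\eta Rw,\qquad u=\operatorname{Im}\zeta,\qquad\Phi=d(\nu(u),\mathfrak G)\in[0,2],\qquad\Psi=\Gamma N\eta\,\Phi,$$
with $\Gamma=C^2/(\tau^2\delta)$, and draw $w$ from $\pi_W$. We check three properties.

**(a) On $\mathcal B$, we have $\Phi\ge\delta$ with probability tending to one.** By the Ward identity, $\int\|\zeta\|_N^2\,d\mu=k\tau^2\langle\operatorname{Im}g\rangle$. The symmetric set $\mathcal C=\{w:\|\eta Rw\|_N\le\delta\}$ thus has $\mu$-measure at least $\frac12$. The Cameron–Martin formula and symmetry give
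$$\mu(u_0+\mathcal C)\ge\tfrac12e^{-C^2N\eta/2\tau^2}.$$
Since $\eta R=i-iLR$, every $w\in u_0+\mathcal C$ satisfies $\|u-u_0\|_N\le\delta+\delta_N$. Thus $\Phi\ge2\delta$ on this set, for large $N$. It follows that $\pi_W(\Phi<\delta)\le2e^{-C^2N\eta/2\tau^2}\to0$.

**(b) The norm $\|\zeta\|_N$ is tight, and hence so is $\zeta_y$.** Under $\mu$, this norm is a $\tau(N\eta)^{-1/2}$-Lipschitz function of a standard Gaussian vector. It exceeds its mean by $t$ with probability at most $e^{-t^2N\eta/2\tau^2}$. On the other hand, $d\pi_W/d\mu\le e^{2\Gamma N\eta}$.

**(c) Lemma 3.2 applies.** Resample at $y$, keeping $w$ fixed. By (2.5),
$$u_x'-u_x=-\operatorname{Im}(\Delta\omega\,\zeta_yr_x),\qquad g_x'-g_x=-\Delta\omega\,r_x^2.\tag{3.1}$$
Write $\partial_j$ for the derivative in $u^j$. By Taylor's formula, $N\eta\langle\varphi_i(m,u)\rangle$ changes by at most
$$T\Big(\sum_j\big|(\eta R\,\partial_j\varphi_i(m,u))(y)\big|+\eta\|r\|^2+\eta\Big),$$
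where $T$ is tight and does not depend on $i$. Since $\|\eta R\|\le1$, each term in the sum has mean square at most one over $y$. Also $\eta\|r\|^2=\operatorname{Im}g_y$. Summing with the weights $2^{-i}$ shows that $\Psi-\Psi'$ is tight.

We keep this choice of $w$ in the next two sections.

## 4. Step 2: Mixing

For an integer $n$, put $\eta_l=2^l\eta$ and
$$A=Q+iP=\frac1n\sum_{l=1}^n\eta_lR^{\eta_l},$$
with $Q$ and $P$ real symmetric. Since $\sum_l\eta_l|\lambda|/(\lambda^2+\eta_l^2)\le4$ for all real $\lambda$, we have
$$\|Q\|\le4/n,\qquad0\le P\le1,\qquad P\le4^n\eta\operatorname{Im}R.\tag{4.1}$$
We write $Y\approx\tilde Y$ if $\lim_n\limsup_N\mathbb P(|Y-\tilde Y|>\epsilon)=0$ for every $\epsilon>0$. The choice of $w$ does not depend on $n$. By Lemma 3.2, therefore, $Y\approx0$ implies $Y'\approx0$ for any function $Y$ of $(W,w,y)$.

For a real function $K$ on $V_N$, put
$$a(K)=(AKR)(y,y),\qquad b(K)=(AK\bar R)(y,y).$$

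**Lemma 4.1.** *Let $h$ be a real vector depending on $(W,w,y)$. Suppose that $(Qh)(y)\approx0$ and that $\eta(R^{\eta_l}h)(y)$ is tight for each $l$. Suppose also that*
$$h'=h-\sum_{j\le k}K_j\operatorname{Im}(\Delta\omega\beta_jr)+e,$$
*with $K_j$ uniformly bounded, $\beta_j\in\mathbb C$ tight, and $\sqrt\eta\,\|e\|\to0$. Then*
$$\operatorname{Im}g_y\,(Ph)(y)\approx\frac12\sum_j\operatorname{Im}\Big(\frac\omega{\bar\omega}\,\beta_j\,a(K_j)-\bar\beta_j\,b(K_j)\Big).$$

*Proof.* Resampling multiplies row $y$ of $R^{\eta_l}$ by $(1+\Delta R^{\eta_l}(y,y))^{-1}$. By the plateau property this factor is $\omega+o(1)$. The row has norm at most $(\operatorname{Im}g_y/\eta)^{1/2}$. So for fixed $n$,
$$(A'h')(y)=\omega(Ah)(y)-\frac1{2i}\sum_j\big(\Delta\omega^2\beta_j\,a(K_j)-\Delta|\omega|^2\bar\beta_j\,b(K_j)\big)+o(1).$$
Take real parts, and use $(Qh)(y)\approx0\approx(Q'h')(y)$. Then insert the last formula of (2.5) and divide by $\Delta|\omega|^2$. ∎

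**Proposition 4.2.** *Let $K(x)=\varphi(m_x,u_x)$, with $\varphi\in C_c^\infty(\Omega)$ real. Then*
$$a(K)\approx0,\qquad b(K)\approx2\langle K\rangle_\eta\operatorname{Im}g_y.$$

*Proof under* (MIX). By (2.6), we may replace $K$ by the constant $\langle K\rangle_\eta$. The claim then follows from the plateau property and the identities
$$\eta_lR^{\eta_l}R=\frac{2^l}{i(2^l-1)}(R^{\eta_l}-R),\qquad\eta_lR^{\eta_l}\bar R=\frac{2^l}{i(2^l+1)}(R^{\eta_l}-\bar R).\qquad∎$$

*Proof under* (EXP). Put $q=QK\operatorname{Im}R$ and $p=PK\operatorname{Im}R$. By (4.1),
$$\|q\|_1\le CN\langle\operatorname{Im}g\rangle/n,\qquad\|p\|_1\le CN\langle\operatorname{Im}g\rangle.$$
The degrees are bounded, so the trace norm controls the sum of the moduli of the entries within any fixed distance of the diagonal. Hence the entries of $q$ near $y$ are $\approx0$, and those of $p$ are tight uniformly in $n$.

*The local form of $p$.* Let $x$ be within a fixed distance of $y$. We apply Lemma 4.1 to $h=K\operatorname{Im}R\,\delta_x$, with $\beta=R(y,x)$ and $e=(K'-K)\operatorname{Im}R'\delta_x$. By (3.1), $|K'(z)-K(z)|\le T\min(|r_z|,1)$ with $T$ tight. For $v,t\ge0$ we have $v\min(t,1)\le v\min(v,1)+t\min(t,1)$. So Lemma 2.3, applied at $x$ and at $y$, gives $\sqrt\eta\|e\|\to0$. Writing $a=a(K)$ and $b=b(K)$, we obtain
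$$\operatorname{Im}g_y\;p(y,x)\approx\tfrac12\operatorname{Im}\big((\omega/\bar\omega)\,R(y,x)\,a-\bar R(y,x)\,b\big).\tag{4.2}$$

Only $\omega/\bar\omega$ depends on $W_y'$ here. Take $x=y$ and three independent copies of $W'_y$. In any limit in law, the three values of $\omega/\bar\omega$ are distinct points of the unit circle, so their differences span $\mathbb C$ over $\mathbb R$. Subtracting the three relations gives $a\approx0$.

Next, $(a-b)/2i=q(y,y)+ip(y,y)$, so $b\approx2p(y,y)$. Put $c_x=p(x,x)/\operatorname{Im}g_x$. We have shown that
$$b\approx2c_y\operatorname{Im}g_y,\qquad p(y,x)\approx c_y\operatorname{Im}R(y,x).\tag{4.3}$$

*The function $c$ is locally constant.* Take subsequential local limits in law of $(G_N,y,W,R,p)$, first as $N\to\infty$ and then as $n\to\infty$. By (4.3), the final limit satisfies $p(x,x')=c_x\operatorname{Im}\mathcal G(x,x')$ for all $x,x'$.

Let $\mathcal R$ be the space of finitely supported real vectors $v$ with $(\operatorname{Im}\mathcal G)v=0$. By (4.1) and the Ward identity,
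$$|v^Tp\,\delta_x|^2\le4^n\|K\|_\infty^2\,(v,\operatorname{Im}R\,v)\operatorname{Im}g_x.$$
So after the first limit, $v^Tp=0$ for all $v\in\mathcal R$. This survives the second limit by Lusin's theorem: the orthogonal projection onto the elements of $\mathcal R$ supported in a given ball is a measurable function of $(G,o,W)$, whose law does not depend on $n$.

Consequently $\mathcal R$ is stable under multiplication by $c$. It is then stable under polynomials in $c$, and so under indicators of level sets of $c$. Now $\mathcal L\delta_o\in\mathcal R$. For $t\ne c_o$, it follows that the indicator of $\{x\sim o:c_x=t\}$ belongs to $\mathcal R$. By Lemma 2.4 this set is empty. We conclude that $\max_{x\sim y}|c_x-c_y|\approx0$.

*The value of the constant.* Apply (EXP) to the level sets of $\arctan c$. Since $c_y$ is tight, this gives $c_y\approx\bar c$, where $\bar c$ is a median of $c$. By Cauchy–Schwarz, $c_x^2\operatorname{Im}g_x\le(PK\operatorname{Im}R\,KP)(x,x)$, so
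$$\langle c^2\operatorname{Im}g\rangle\le\|K\|_\infty^2\langle\operatorname{Im}g\rangle.$$
As $\operatorname{Im}g_y$ is uniformly integrable, we deduce
$$\bar c\,\langle\operatorname{Im}g\rangle\approx\langle c\operatorname{Im}g\rangle=N^{-1}\operatorname{tr}(K\operatorname{Im}R\,P)\approx\langle K\operatorname{Im}g\rangle.$$
The last step uses (2.2) and $0\le\operatorname{Im}R\,(1-P)\le\frac1n\sum_l2^{-l}\operatorname{Im}R^{\eta_l}$. Thus $c_y\approx\langle K\rangle_\eta$, and (4.3) concludes. ∎

## 5. Step 3: All quasimodes are Gaussian

Let $F\in C_c^\infty(\Omega)$ be real, and put $h=F(m,u)$ and $K_j=\partial_jF(m,u)$. By (4.1), $(Qh)(y)\approx0$. By (3.1) and Taylor's formula, $h'$ has the form required in Lemma 4.1, with $\beta_j=\zeta_y^j$ and $|e_x|\le T|r_x|\min(|r_x|,1)$ for a tight $T$. This bound covers $x=y$ as well, because $1/|r_y|$ is tight. Lemmas 2.3 and 4.1 and Proposition 4.2 give
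$$(PF(m,u))(y)\approx\sum_j\langle s\,\partial_jF(m,u)\rangle\,u_y^j.\tag{5.1}$$

Fix a countable $C^1$-dense family of functions $F$ containing the cutoffs used below. Let $n=n_N\to\infty$ so slowly that the error in (5.1) tends to zero in probability for each of them. By (a), (b) and (DOS), we can pick realizations of $(W,w)$ along a subsequence with the following properties:

- $\nu(u)$ converges to some $\nu\notin\mathfrak G$;
- $\|u\|_N$ is bounded, and $\operatorname{Im}g$ is uniformly integrable over the vertices;
- the error in (5.1) tends to zero outside $o(N)$ vertices.

This error is bounded in $\|\cdot\|_N$, so its average modulus tends to zero. For $F,\tilde F$ in the family we obtain
$$\langle\tilde F\cdot PF\rangle\to\sum_j\mathbb E_\nu[\tilde Fu^j]\ \mathbb E_\nu[s\,\partial_jF],\qquad s=\operatorname{Im}g/\mathbb E_\nu\operatorname{Im}g.\tag{5.2}$$

Put $\Sigma_{ij}=\mathbb E_\nu[u^iu^j]$. Let $F_M=u^i\chi(u/M)\chi_M(m)$, where $\chi$ is a smooth cutoff equal to one near zero, and the smooth cutoffs $\chi_M$ increase to one. As $M\to\infty$, we have $F_M\to u^i$ in $L^2(\nu)$ and $\partial_jF_M\to\delta_{ij}$ boundedly. So (5.2) gives
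$$\lim_M\lim_N\langle F_M\cdot(1-P)F_M\rangle=\Sigma_{ii}-\Sigma_{ii}=0.$$
Since $0\le1-P\le1$, Cauchy–Schwarz shows that $\langle F_M\cdot(1-P)F\rangle$ vanishes in the same limit. Taking $\tilde F=F_M$ in (5.2) therefore yields
$$\mathbb E_\nu[u^iF]=\sum_j\Sigma_{ij}\,\mathbb E_\nu[s\,\partial_jF].$$

This identity extends by approximation to $F=\varphi(m)e^{it\cdot u}$. The conditional characteristic function $\phi$ of $u$ given $m$ then solves $\nabla\phi(t)=-s\Sigma t\,\phi(t)$. So $u$ has conditional law $N(0,s\Sigma)$, and $\nu\in\mathfrak G$. This contradiction proves Proposition 3.1. ∎

## 6. Step 4: Down to the level spacing

### 6.1. The Green function

We prove conclusion (1). Put $\varepsilon^{(j)}=\max(2^{-j}\eta,\varepsilon_N)$ for $0\le j\le J$, where $J$ is the first index with $\varepsilon^{(J)}=\varepsilon_N$. Let
$$D_j=\frac1N\sum_x\min\big(|R^{\varepsilon^{(j)}}(x,x)-g_x|,1\big).$$
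Fix $0<\delta<1/20$, and draw independent thresholds $t_j$ uniformly in $[\delta,2\delta]$. Let $\mathcal A$ be the event that $D_j>t_j$ for some $j$. On $\mathcal A$, let $j_*$ be the first such index, let $\varepsilon=\varepsilon^{(j_*)}$, and let $\sigma$ be a median of
$$Y_x=\operatorname{Im}R^\varepsilon(x,x)/\operatorname{Im}g_x.$$
Off $\mathcal A$, put $\varepsilon=\varepsilon_N$ and $\sigma=0$. We check the hypotheses of Lemma 2.1.

Resampling changes $D_j$ by at most $4/(N\varepsilon^{(j)})$. It therefore changes $(1_{\mathcal A},\varepsilon)$ with probability at most
$$\sum_j\frac4{\delta N\varepsilon^{(j)}}\le\frac{12}{\delta N\varepsilon_N}\to0.$$
By (2.4) and (DOS), $Y_y$ and $\sigma$ are tight. Since $\eta$ is a plateau, $\varepsilon/\eta\to0$ on $\mathcal A$.

Given $W$ and the thresholds, let $u$ be a centred Gaussian vector with covariance $\operatorname{Im}R^\varepsilon$. By (2.4), $\mathbb E_u\|u\|_N^2\le C$ with probability tending to one. Also
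$$\mathbb E_u\|LRu\|_N^2\le(\varepsilon/\eta)\langle\operatorname{Im}g\rangle.$$
So Proposition 3.1 gives $d(\nu(u),\mathfrak G)\to0$ on $\mathcal A$.

By the Gaussian Poincaré inequality, $\langle\varphi_i(m,u)\rangle$ has conditional variance at most $1/(N\varepsilon)$. Thus $\nu(u)$ is asymptotically equal to its conditional mean. Under that mean, $u/\sqrt{\operatorname{Im}g}$ has characteristic function $\langle e^{-t^2Y/2}\rangle$. Any limit of this function is Gaussian. By uniqueness of Laplace transforms, any limit of the empirical law of $Y$ is a point mass. Hence $Y_y-\sigma\to0$ on $\mathcal A$.

Lemma 2.1 now gives $D_{j_*}\to0$ on $\mathcal A\cap\{\sigma\ge\frac14\}$. Since $D_{j_*}>\delta$, this event has probability $o(1)$.

On the other hand $D_{j_*-1}\le2\delta$. So at least $9N/10$ vertices satisfy $|R^{\varepsilon^{(j_*-1)}}(x,x)-g_x|\le20\delta$. If such a vertex has $\operatorname{Im}g_x\ge40\delta$, then $Y_x\ge\frac14$, because consecutive scales differ by a factor at most two. Thus $\sigma\ge\frac14$ on $\mathcal A$, unless at least $N/4$ vertices have $\operatorname{Im}g_x<40\delta$. Consequently
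$$\mathbb P(D_J>2\delta)\le\mathbb P(\mathcal A)\le4\,\mathbb P(\operatorname{Im}g_y<40\delta)+o(1).$$
Letting $\delta\to0$ proves (1). ∎

### 6.2. The eigenfunctions

Let $N\varepsilon\to\infty$ and $\varepsilon\le\eta$. By (1), $1/\operatorname{Im}S^\varepsilon$ is tight. Then (1) and (2.2) give $N^{-1}\operatorname{tr}\operatorname{Im}R^\varepsilon-\pi\kappa_N\to0$. If $4\varepsilon\le\eta$, the inequality
$$\operatorname{tr}\operatorname{Im}R^\varepsilon\le\varepsilon^{-1}\#\{j:|\lambda_j-E|\le4\varepsilon\}+\tfrac12\operatorname{tr}\operatorname{Im}R^{4\varepsilon}$$
shows that the number of eigenvalues within $4\varepsilon$ of $E$ tends to infinity. This holds however slowly $N\varepsilon$ grows. So $N(\lambda_j-E)$ is tight for each $j$.

For fixed $\ell$, the variable $1/\operatorname{Im}S^{\ell/N}$ is also tight. Otherwise, along a subsequence, we would have $\operatorname{Im}S^{\ell/N}<b_N$ with probability bounded below, where $b_N\to0$ as slowly as we wish. At the scale $\varepsilon=\ell/(N\sqrt{b_N})$, monotonicity would give $\operatorname{Im}S^\varepsilon<\sqrt{b_N}$, contradicting the previous paragraph. By (2.2), $\operatorname{Im}R^{\ell/N}(y,y)$ is therefore uniformly integrable. Moreover
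$$N\psi_j(x)^2\le2\ell\operatorname{Im}R^{\ell/N}(x,x)\quad\text{if }|\lambda_j-E|\le\ell/N.\tag{6.1}$$
This proves the assertion about $M_\alpha$.

Finally, let $u=\sqrt N(\psi_1,\dots,\psi_k)$. Then $\|LRu\|_N\le\sqrt k\,|\lambda_k-E|/\eta\to0$. By Proposition 3.1, every limit in law of $\nu(u)$ lies in $\mathfrak G$. By (6.1), the relations $\langle u^iu^j\rangle=\delta_{ij}$ pass to the limit. Hence the empirical law of $(\xi_1,\dots,\xi_k)$ is asymptotically $\gamma_k$, independently of the mark $m$. This proves (2). ∎

## 7. Step 5: From eigenfunctions to eigenvalues

### 7.1. The microscopic resolvent

Let $y_1,\dots,y_k$ be independent uniform vertices. Put $\mathbf g=\operatorname{diag}(g_{y_a})$ and $v_j=(\xi_j(y_a))_{a\le k}$. For $z\in\mathbb C^+$, let $M(z)$ be the $k\times k$ matrix with entries $(L-z/N)^{-1}(y_a,y_b)$. Define
$$Z_N(z)=(\operatorname{Im}\mathbf g)^{-1/2}(M(z)-\operatorname{Re}\mathbf g)(\operatorname{Im}\mathbf g)^{-1/2}=-\frac{\operatorname{Re}\mathbf g}{\operatorname{Im}\mathbf g}+\frac1{\pi\kappa_N}\sum_j\frac{v_jv_j^T}{N(\lambda_j-E)-z}.$$
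The Ward identity gives $\mathbb E|M_{ab}(i\ell)|^2\le C/\ell$ for $a\ne b$. Together with (1), this shows that
$$Z_N(i\ell)\to iI\quad\text{as }N\to\infty\text{ and then }\ell\to\infty.\tag{7.1}$$
In particular the Herglotz functions $Z_N$ are tight for locally uniform convergence.

Pass to a subsequence along which all these objects converge jointly in law, for every $k$. We include the marks at the $y_a$ and the empirical law of all the marks. Let $\nu^0$ be the limit of the latter. It determines $\kappa=\lim\kappa_N$ and is unchanged by resampling. **We condition on $\nu^0$ from now on.** Put
$$x_j=\lim N\kappa_N(\lambda_j-E),\qquad\mathcal X=\{x_j\},\qquad Z(z)=\lim Z_N(z/\kappa_N).$$

By (2.3), the $x_j$ are distinct, and the number of them in a bounded interval has finite mean. By Section 6.2, the $v_j$ are i.i.d. with law $\gamma_k$. The family $(v_j)$, the set $\mathcal X$ and the marks at the $y_a$ are independent.

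By (7.1), the Herglotz representation of $Z$ has no linear term, and
$$Z(z)=iI+\lim_{\ell\to\infty}\frac1\pi\sum_jv_jv_j^T\Big(\frac1{x_j-z}-\frac1{x_j-i\kappa\ell}\Big).\tag{7.2}$$
Define the scattering matrix $\Theta=(Z-i)(Z+i)^{-1}$.

**Lemma 7.1.** *For every unitary $U$, the functions $U\Theta U^T$ and $\Theta$ have the same law.*

*Proof.* For real orthogonal $U$ this follows from (7.2).

Before the limit, put $\mathbf u=\mathbf g/|\mathbf g|$ and $B=(\operatorname{Im}\mathbf g)^{1/2}/|\mathbf g|$. The Woodbury formula gives
$$(Z_N-i)(Z_N+i)^{-1}=\mathbf u\,\big[I-2iB(\bar{\mathbf g}^{-1}-M^{-1})^{-1}B\big]\,\mathbf u.$$
Resample at $y_1$. This adds $\Delta$ to the $(1,1)$ entries of both $\bar{\mathbf g}^{-1}$ and $M^{-1}$, and leaves $B_{11}$ unchanged. The other entries of $\mathbf g$ change by $o(1)$. In the limit, therefore,
$$\Theta'=U_\phi\Theta U_\phi,\qquad U_\phi=\operatorname{diag}(e^{i\phi},1,\dots,1),\qquad e^{i\phi}=\omega/|\omega|.$$

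The angle $\phi$ is a function of the mark at $y_1$ and of the new potential. It has no atoms, and it is independent of $\Theta$ by (7.2). Since $\Theta'$ has the law of $\Theta$, we may iterate with independent copies of $\phi$. Their sums become uniform on the circle, because the nontrivial Fourier coefficients of $\phi$ have modulus less than one. So the law of $\Theta$ is invariant under every $U_\phi$. These matrices and the orthogonal group generate $U(k)$. ∎

### 7.2. The eigenphases

On the real axis, $\Theta$ is symmetric and unitary. It is meromorphic and bounded there, hence analytic. The group $U(k)$ acts transitively on symmetric unitary matrices. By Lemma 7.1, $\Theta(0)$ thus follows the circular orthogonal ensemble $\mathrm{COE}(k)$.

Let $\theta_a(t)$ be the real analytic branches of the eigenphases of $\Theta(t)$, with all their translates by $2\pi\mathbb Z$. They are strictly increasing, because $dZ/dt>0$ off $\mathcal X$.

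No branch vanishes off $\mathcal X$, since $I-\Theta=2i(Z+i)^{-1}$ is invertible there. Near $x_j$, the matrix $Z(t)$ has exactly one unbounded eigenvalue, equal to $|v_j|^2/(\pi(x_j-t))+O(1)$. So exactly one branch vanishes at $x_j$, and it satisfies
$$1/\dot\theta_a(x_j)=|v_j|^2/2\pi.$$

Fix $T>2$ and put
$$Y_\alpha=\sum_a\ \sum_{|t|\le T,\ \theta_a(t)=\alpha}\Big|\frac1{\dot\theta_a(t)}-\frac k{2\pi}\Big|.$$
The $|v_j|^2$ have law $\chi^2_k$ and are independent of $\mathcal X$. So $\mathbb EY_0\le C_T\sqrt k$, with $C_T$ independent of $k$. By Lemma 7.1 with scalar $U$, the law of $Y_\alpha$ does not depend on $\alpha$. Put $\vartheta_a=k\theta_a/2\pi$. A change of variables gives
$$\epsilon_k:=\sum_a\int_{-T}^T1_{\{|\vartheta_a(t)|\le T\}}\,|1-\dot\vartheta_a(t)|\,dt=\int_{-2\pi T/k}^{2\pi T/k}Y_\alpha\,d\alpha,\qquad\mathbb E\epsilon_k=O(k^{-1/2}).$$

While the graph of $\vartheta_a$ stays in $[-T,T]^2$, the function $\vartheta_a(t)-t$ varies by at most $\epsilon_k$. Suppose $\epsilon_k<1$. If $\vartheta_a$ vanishes at a point $x$ with $|x|\le T/2$, then $|x+\vartheta_a(0)|\le\epsilon_k$. Conversely, if $|\vartheta_a(0)|\le T/2$, then $\vartheta_a$ has its unique zero within $\epsilon_k$ of $-\vartheta_a(0)$.

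So on compact sets, $\mathcal X$ is matched with $\{-\vartheta_a(0)\}$ up to an error that vanishes as $k\to\inf􏰀ty$. The latter process consists of the rescaled eigenphases of $\mathrm{COE}(k)$, which converge to $\mathrm{Sine}_1$ [Fo]. The law of $\mathcal X$ does not depend on $k$, so it is $\mathrm{Sine}_1$. This proves (3), and completes the proofs of Theorems 1.1 and 1.3. ∎

## 8. The converse statements

*Proof of Proposition 1.2.* Take $\eta=\ell/N$ with $\ell$ fixed.

For $|f|\le1$, put $t=\langle sf\rangle$. Then $(\psi_i,(f-t)\psi_j)=\langle fs(\xi_i\xi_j-\delta_{ij})\rangle$. By duality,
$$\sup_f\sum_{i,j\le k}|(\psi_i,(f-t)\psi_j)|^2=\sup_{\sum c_{ij}^2=1}\Big\langle s\,\Big|\sum_{i,j\le k}c_{ij}(\xi_i\xi_j-\delta_{ij})\Big|\Big\rangle^2.$$
By (2) and uniform integrability, this is at most $2+o(1)$ for each $k$. Only a tight number of eigenvalues lie within $m\eta$ of $E$. The terms of $\mathrm{Var}_\eta(f-t)$ involving another eigenvalue sum to at most $8\langle\operatorname{Im}g\rangle/m^2$. Letting $m\to\infty$ after $N$ gives $\sup_f\mathrm{Var}_\eta(f-t)\le2/\ell+o(1)$.

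Next fix $c>0$. By (3), on $\{\kappa_N\ge c\}$ at least $c\ell$ eigenvalues lie within $\eta$ of $E$, up to an event whose limiting probability vanishes as $\ell\to\infty$. In that case
$$\operatorname{Im}R^\eta(y,y)\ge\frac{s_y}{2\ell}\sum_{j\le c\ell}\xi_j(y)^2.$$
By (2), the right side exceeds $cs_y/4$, up to another such event. Letting $\ell=\ell_N\to\infty$ slowly gives (MIX) and (DOS). ∎

*Proof of Corollary 1.4.* We now let $E$ vary. Put
$$n_N^F(E)=\tfrac12\,\mathbb E\sum_{|\lambda_j-E|\le1/N}F(M_\alpha(\psi_j)).$$
By (2.3), the number of terms is bounded in $L^2$, uniformly in $E$ and $N$. The average in the corollary equals $\int_In_N^F+O(1/N)$. By (BSC), the bounded functions $n_N^1$ converge weak-$*$ to the density of $\mathcal N$.

For $E\in I_{ac}$, Theorem 1.3 shows that $n_N^F-F(0)n_N^1\to0$ as $N\to\infty$ and then $\alpha\to0$. By bounded convergence, $I\cap I_{ac}$ contributes $F(0)\mathcal N(I\cap I_{ac})$.

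For the remaining energies, put $\phi_N(E)=\mathbb E\min(\operatorname{Im}R^{1/N}(y,y),1)$. By concavity, its convolution with the Poisson kernel of width $\varepsilon$ is at most $\mathbb E\min(\operatorname{Im}R^{\varepsilon+1/N}(y,y),1)$. Let $N\to\infty$ and then $\varepsilon\to0$. Every weak-$*$ limit of $\phi_N$ is then at most $\mathbb E\min(\operatorname{Im}\mathcal G(o,o),1)$ almost everywhere. Hence $\phi_N\to0$ in $L^1(I\setminus I_{ac})$.

By (6.1), $\langle\min(N\psi_j^2,1)\rangle\to0$ for the eigenfunctions counted in $n_N^F(E)$, in measure with respect to $dE\otimes\mathbb P$ on $I\setminus I_{ac}$. For such an eigenfunction, the set $\{N\psi_j^2>1\}$ has $o(N)$ vertices and carries mass $1-o(1)$. So $M_\alpha(\psi_j)\to1$, and $I\setminus I_{ac}$ contributes $F(1)\mathcal N(I\setminus I_{ac})$. ∎
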